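# CARLESON MEASURES FOR BERGMAN AND FOCK SPACES OVER ARBITRARY PLANE DOMAINS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Carleson measures for the Bergman space $A^2(\Omega)$ of an arbitrary open set $\Omega\subset\mathbb C$. Nothing is assumed about the boundary or the connectivity, and all constants are absolute. Each disk determines a condenser in the complement of $\Omega$, and the criterion consists of testing conditions for the Cauchy transform with respect to the equilibrium charges of these condensers. We deduce the corresponding result for weighted Fock spaces over $\Omega$. We also show that the Cauchy transform cannot be avoided, and that testing on reproducing kernels is not enough.

## 1. Introduction

Carleson measures for the Bergman space of the disk were described by Oleinik and Pavlov [14] and Hastings [7]; see also [11]. Cho, Choe and Koo [3, Theorem 5.13] described them for the Fock-Sobolev spaces of every real order, which they had identified with weighted Fock spaces. Results of the same type are known for simply connected domains [6] and for domains of bounded intrinsic geometry [19]. In all these cases the answer is a bound on the masses of suitable balls, and the proof depends on the geometry of the domain. Here we solve the Hilbert space problem in one variable with no hypothesis on the domain. To our knowledge, no characterization was known for general infinitely connected domains.

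Let $\Omega\subset\mathbb C$ be open and put $E=\widehat{\mathbb C}\setminus\Omega$. The Bergman space $A^2(\Omega)$ consists of the holomorphic functions in $L^2(\Omega,dA)$, where $dA$ is area measure. Given a positive Borel measure $\mu$ on $\Omega$, finite on compact sets, let $\|\mu\|_\Omega\in[0,\infty]$ be the best constant in
$$\int|f|^2\,d\mu\le\|\mu\|_\Omega\int_\Omega|f|^2\,dA,\qquad f\in A^2(\Omega).$$
We call $\mu$ a *Carleson measure* when $\|\mu\|_\Omega<\infty$.

Let $B=B(a,r)$ be an open disk, and write $sB=B(a,sr)$. Let $w_B$ be the equilibrium potential of the condenser with plates $E\cap\overline B$ and $E\setminus2B$. Thus $w_B$ is bounded, harmonic off the plates, and quasi-everywhere equal to $1$ on the first plate and $0$ on the second. We put
$$\nu_B=|\Delta w_B|,$$
with $\nu_B=0$ if a plate is polar. The Cauchy transform of a measure $\lambda$ is $\mathcal C\lambda(z)=\int(z-\zeta)^{-1}d\lambda(\zeta)$.

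Our main result (Theorem 6.1) says that **$\mu$ is a Carleson measure if and only if, with $M$ independent of $B$,**
$$\int|\mathcal C(\varphi\nu_B)|^2\,d\mu\le M\int|\varphi|^2\,d\nu_B\qquad\text{whenever }\int\varphi\,d\nu_B=0,\tag{1.1}$$
**and that this can be decided by testing on squares.** To state the tests, we move the plates into a fixed position by the map
$$\tau_B(z)=\frac{r}{z-a-3r/2}.$$
Let $\tilde\nu_B$ be the image of $\nu_B$ under $\tau_B$. Let $\tilde\mu_B$ be the image of $|\tau_B'|^2\mu$, restricted to $B(0,4)$. The tests are the following inequalities, for all disks $B$ with $\nu_B\neq0$ and all half-open squares $Q$ with sides parallel to the axes:
$$\nu_B(\widehat{\mathbb C})\int\frac{r^2\,d\mu(z)}{(r+|z-a|)^4}\le M,\qquad \tilde\nu_B(Q)\,\tilde\mu_B(Q)\le M|Q|,\tag{1.2}$$
$$\int|\mathcal C(1_Q\tilde\nu_B)|^2\,d\tilde\mu_B\le M\tilde\nu_B(Q),\qquad \int|\mathcal C(1_Q\tilde\mu_B)|^2\,d\tilde\nu_B\le M\tilde\mu_B(Q).\tag{1.3}$$
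The last inequality is meant in the usual weak sense:
$$\Big|\int_Q\mathcal C(\varphi\tilde\nu_B)\,d\tilde\mu_B\Big|^2\le M\tilde\mu_B(Q)\int|\varphi|^2d\tilde\nu_B,\qquad\varphi\in\mathcal S.$$
Here $\mathcal S$ is the span of the products of a polynomial in $z,\bar z$ and the indicator of a square.

The closest earlier result concerns model spaces. Their Carleson problem is a two weight problem for the Cauchy transform of a Clark measure, and it was solved by Lacey, Sawyer, Shen, Uriarte-Tuero and Wick [9]. That reduction is given by a unitary operator. We have no such representation of $A^2(\Omega)$, and the reduction to (1.1) is our main task. Necessity is proved in Section 2. Sufficiency combines a local estimate (Section 3) with a covering of $\Omega$ by level sets of harmonic measure (Section 4).

The passage to (1.3) requires a two weight $T1$ theorem for the Cauchy transform. Such theorems are proved in [9, 10] when one measure lies on a line or a smooth curve. Recent two weight testing theorems for the Riesz transform and the Bergman projection appear in [17, 18], and polynomial testing is used in [17] as it is here. We prove the version we need in Section 5, without claiming priority for it.

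Section 7 contains applications to weighted Fock spaces, compact embeddings and reproducing kernels.

*Constants.* We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ when also $Y\lesssim X$. In Sections 2–6 the constant $C$ depends at most on a parameter $\delta$, which is given an absolute value in Section 4.

## 2. Some basic properties

If $E$ is polar, then $A^2(\Omega)=\{0\}$ and every $\nu_B$ vanishes. So we assume that $E$ is not polar. We use classical potential theory freely; see [1, 2, 15].

We write $\omega_z$ for harmonic measure at $z\in\Omega$, the law of the point where Brownian motion from $z$ first meets $E$. It is a probability measure without atoms. The capacity $\operatorname{Cap}(K_1,K_0)$ of a condenser is the Dirichlet integral of its potential. The value $w_B(z)$ is the probability of meeting the first plate before the second, so
$$\omega_z(\overline B)\le w_B(z)\le\omega_z(2B).\tag{2.1}$$
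Also $w_B\in W^{1,2}(\widehat{\mathbb C})$ and $-\Delta w_B=\nu^+-\nu^-$, where $\nu^\pm$ are positive measures of equal mass and finite energy on the two plates.

On the sphere we use
$$d(z,x)=\frac{|z-x|}{\sqrt{1+|z|^2}\sqrt{1+|x|^2}},\qquad dm=\frac{dA(x)}{(1+|x|^2)^2},$$
and call $d$-balls *caps*. All our conditions are invariant under affine maps $\tau$, provided $\mu$ is replaced by the image of $|\tau'|^2\mu$.

**Lemma 2.1.** *For $B=B(0,1)$, the measure $\nu=\nu_B$ satisfies*
$$\sup_x\int\log\frac2{d(x,\xi)}\,d\nu(\xi)\lesssim1.\tag{2.2}$$

*Proof.* In $2B$ the function $w_B$ is superharmonic, lies between $0$ and $1$, and has Riesz measure $\nu^+$. Hence the Green potential of $\nu^+$ in $2B$ is at most $1$. For $\xi\in\overline B$ and $x\in\frac32B$, the Green function is comparable to $\log(2/d(x,\xi))$. This bounds the mass of $\nu^+$ and gives (2.2) for $\nu^+$. For $\nu^-$, apply the same argument to $1-w_B(2/z)$. $\square$

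Next we recall Wiener's estimates. Put
$$c(\xi,t)=\operatorname{Cap}\big(E\cap\overline B(\xi,t),\,\widehat{\mathbb C}\setminus B(\xi,2t)\big),\qquad c^*(\xi,t)=\operatorname{Cap}\big(\overline B(\xi,t),\,E\setminus B(\xi,2t)\big).$$
Both are $\lesssim1$. Let $q(z,T)$ be the probability that Brownian motion from $z$ meets $E$ before leaving $B(z,T)$.

**Lemma 2.2.** *Let $y\in\Omega$, $\xi\in\mathbb C$ and $T>0$, and let $t$ run over $2^{\mathbb Z}T$.*

(a) *If $\omega_y(\widehat{\mathbb C}\setminus B(\xi,2T))\ge\theta$, then $\sum_{|y-\xi|\le t\le T}c(\xi,t)\lesssim\log(1/\theta)$.*

(b) *If $\omega_y(\overline B(\xi,T))\ge\theta$, then $\sum_{T\le t\le|y-\xi|/2}c^*(\xi,t)\lesssim\log(1/\theta)$.*

(c) $q(y,T)\lesssim\sum_{t\le T}c(y,t)$.

*Proof.* The Green function of $B(\xi,2t)$ is bounded below on $\overline B(\xi,t)\times\overline B(\xi,t)$. So a path starting in $\overline B(\xi,t)$ meets $E$ before leaving $B(\xi,2t)$ with probability $\gtrsim c(\xi,t)$. The strong Markov property gives (a), and inversion gives (b).

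Let $\lambda$ be the capacitary measure of $E\cap\overline B(y,T)$ in $B(y,2T)$. Its Green potential is at most $1$, so $\lambda(\overline B(y,t))\le c(y,t)$ for $t\le T$. The potential at $y$ equals $\frac1{2\pi}\int_0^{2T}\lambda(\overline B(y,s))\frac{ds}s$ and dominates $q(y,T)$. This proves (c). $\square$

**Proposition 2.3.** *Inequality (1.1) holds with $M\lesssim\|\mu\|_\Omega$. Moreover, (1.1) implies (1.2), with $CM$ in place of $M$, and*
$$\int|\mathcal C(\varphi\tilde\nu_B)|^2\,d\tilde\mu_B\lesssim M\int|\varphi|^2\,d\tilde\nu_B\qquad\text{for all }\varphi\in L^2(\tilde\nu_B).\tag{2.3}$$

*Proof.* Let $z_0$ be the pole of $\tau=\tau_B$. We have
$$\frac{\tau'(z)}{\tau(z)-\tau(\zeta)}=\frac1{z-\zeta}-\frac1{z-z_0}.\tag{2.4}$$
Hence $\mathcal C\lambda=\tau'\cdot\mathcal C(\tau_*\lambda)\circ\tau$ when $\lambda$ has total mass zero, and we may work in the coordinate $\tau$. There both plates lie in $\overline B(0,2)$, the first in $\{\operatorname{Re}\zeta\le-2/5\}$ and the second in $\{\operatorname{Re}\zeta\ge-2/7\}$. Write $\nu=\tilde\nu_B=\nu^++\nu^-$, and let $\kappa$ be the mass of $\nu^+$.

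For $\varphi$ of mean zero, the energy identity, Lemma 2.1 and Schur's test give
$$\int_{\mathbb C}|\mathcal C(\varphi\nu)|^2dA=2\pi\iint\log\frac4{|\zeta-\xi|}\,\varphi(\zeta)\overline{\varphi(\xi)}\,d\nu(\zeta)\,d\nu(\xi)\lesssim\int|\varphi|^2d\nu.$$
This proves the first assertion.

Now assume (1.1). Put $\lambda=\nu^+-\nu^-$ and $b_k=\int\zeta^kd\lambda$, so that $|b_1|\approx\kappa$. The polynomial $p(\zeta)=\zeta^2-(b_2/b_1)\zeta$ has bounded coefficients, and
$$\int p\,d\lambda=0,\qquad p\,\mathcal C\lambda-\mathcal C(p\lambda)=b_1.$$
Also $\mathcal C\lambda(z)=b_1z^{-2}+O(\kappa|z|^{-3})$ at infinity. Consequently
$$|\mathcal C\lambda(z)|+|\mathcal C(p\lambda)(z)|\gtrsim\frac\kappa{1+|z|^2}.$$
We apply (1.1) to both functions. Since $|\tau'|/(1+|\tau|^2)\approx r(r+|z-a|)^{-2}$, we obtain the first inequality in (1.2). In particular $\kappa\,\tilde\mu_B(\mathbb C)\lesssim M$.

At every point, one of $\mathcal C\nu^\pm$ is $O(\kappa)$. Thus $|\mathcal C\nu|\le|\mathcal C\lambda|+C\kappa$. This gives (2.3) for constant $\varphi$, and hence for all $\varphi$. Finally, if $b$ is the center of $Q$, then
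$$\nu(Q)=(z-b)\,\mathcal C(1_Q\nu)(z)-\mathcal C\big((\zeta-b)1_Q\nu\big)(z).$$
Taking norms in $L^2(1_Q\tilde\mu_B)$ gives the second inequality in (1.2). $\square$

## 3. A local estimate

Given $0<\delta<1$ and a disk $B$, put
$$G_B=\{z\in\Omega:\ \omega_z(B)\ge\delta,\ \ \omega_z(\widehat{\mathbb C}\setminus8B)\ge\delta\},$$
$$U_B=\{z\in\Omega:\ \omega_z(2B)\ge\delta/4,\ \ \omega_z(\widehat{\mathbb C}\setminus4B)\ge\delta/4\}.$$
We shall control a holomorphic function on $G_B$ by its values on $U_B$. The main point is that the positive kernel $d^{-2}$ is bounded between separated level sets of a potential.

**Lemma 3.1.** *Let $\lambda$ be a real measure on the sphere such that $\nu=|\lambda|$ satisfies (2.2), and put $u(x)=\int\log d(x,\xi)\,d\lambda(\xi)$. Let $\rho$ be a positive measure with $\rho(\operatorname{supp}\nu)=0$, and suppose that $\nu(D)\rho(D)\le Ms^2$ for every cap $D$ of radius $s$. Then the kernel*
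$$d(z,x)^{-2}\,1_{\{|u(z)-u(x)|\ge\delta\}}$$
*defines an operator from $L^2(\rho)$ to $L^2(m)$ of norm $\lesssim M^{1/2}$.*

*Proof.* Let $\nu(x,t)$ be the mass of the cap with center $x$ and radius $t$, and put $N(x)=\sup_t\nu(x,t)/t$. By (2.2), $\nu(x,t)\lesssim1$, and so $\nu(x,t)\lesssim(tN(x))^{1/2}$. Hence
$$\int\log\Big(1+\frac s{d(x,\xi)}\Big)d\nu(\xi)=\int_0^\infty\frac{s\,\nu(x,t)}{t(t+s)}\,dt\lesssim(sN(x))^{1/2}.$$
Taking $s=d(z,x)$, we obtain
$$|u(z)-u(x)|^2\lesssim d(z,x)\max\{N(z),N(x)\}.\tag{3.1}$$

The set $\{N=\infty\}$ is null for both $m$ and $\rho$. Put $S_j=\{2^j<N\le2^{j+1}\}$. By (3.1), our kernel is dominated by the sum of the kernels
$$d(z,x)^{-2}\,1_{\{s/2<d(z,x)\le s\}}\big(1_{S_j}(x)+1_{S_j}(z)\big),\qquad s=2^{k-j}\le2,\quad k\ge-k_0(\delta).$$

Let $D$ be a cap of radius $2s$. Vitali's lemma gives disjoint caps $D_i$, of radii $t_i<2^{-j}\nu(D_i)$, such that the caps $5D_i$ cover $S_j\cap D$. They lie in $CD$, because $t_i\lesssim s$. Therefore
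$$m(S_j\cap D)\lesssim4^{-j}\nu(CD)^2,\qquad \rho(S_j\cap D)\lesssim M\sum_i\frac{t_i^2}{\nu(D_i)}\le M4^{-j}\nu(CD).$$
Since $\nu(CD)\rho(D)\lesssim Ms^2$ and $m(D)\lesssim s^2$, it follows that
$$s^{-4}\big[m(S_j\cap D)\rho(D)+\rho(S_j\cap D)m(D)\big]\lesssim M4^{-k}\nu(CD).\tag{3.2}$$

Let $T_{j,k}$ be the operator whose kernel contains the factor $1_{S_j}(x)$. Summing (3.2) over caps centered at a maximal $s$-separated set gives
$$\|T_{j,k}g\|^2\lesssim M4^{-k}\int|g(z)|^2\,\nu(z,C2^{k-j})\,d\rho(z).$$
For fixed $k$, the functions $T_{j,k}g$ have disjoint supports, and $\sum_j\nu(z,C2^{k-j})\lesssim1$ by (2.2). Thus $\|\sum_jT_{j,k}\|\lesssim M^{1/2}2^{-k}$. The kernels containing $1_{S_j}(z)$ are treated in the same way after taking adjoints. Summation over $k$ finishes the proof. $\square$

**Proposition 3.2.** *If (1.2) and (2.3) hold for $B$ and for $4B$, then*
$$\int_{G_B}|f|^2\,d\mu\lesssim M\int_{U_B}|f|^2\,dA,\qquad f\in A^2(\Omega).$$

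*Proof.* We may assume that $B=B(0,1)$ and $G_B\ne\emptyset$. Then none of the four plates is polar. Put $u_1=w_B$ and $u_2=1-w_{4B}$. By (2.1), both are at least $\delta$ on $G_B$, and a point of $\Omega$ where both exceed $\delta/4$ lies in $U_B$.

Let $g\in L^2(\mu)$ have norm $1$ and compact support in $G_B$. Define
$$h(x)=\int k(z,x)g(z)\,d\mu(z),\qquad k(z,x)=\frac1{z-x}-\frac{\bar z}{1+|z|^2}.$$
The function $h$ is holomorphic on the sphere off $\operatorname{supp}g$. Note that
$$|k(z,x)|\le\frac1{d(z,x)(1+|z|^2)}.\tag{3.3}$$

Let $u$ be either $u_1$ or $u_2$. Let $\nu=|\Delta u|$, let $\tau$ be the associated Möbius map, and put $d\rho=(1+|z|^2)^{-2}d\mu$. Since $\tau$ is bi-Lipschitz on the sphere, (1.2) gives $\nu(D)\rho(D)\lesssim Ms^2$ for all caps $D$ of radius $s$. We claim that
$$\int|h|^2d\nu\lesssim M,\qquad\int_{\{u<\delta/2\}}|h'|^2dA\lesssim M.\tag{3.4}$$

For the first bound, take a unit vector $\varphi\in L^2(\nu)$ and consider $\int k(z,x)\varphi(x)\,d\nu(x)$. By (2.4) and (3.3), it differs from
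$$1_{\{|\tau(z)|<4\}}\,\tau'(z)\,\mathcal C\big(\tau_*(\varphi\nu)\big)(\tau(z))$$
by at most $C\nu(\widehat{\mathbb C})^{1/2}(1+|z|^2)^{-1}$. So its norm in $L^2(\mu)$ is $\lesssim M^{1/2}$, by (2.3) and (1.2). Duality gives the first bound. The second follows from Lemma 3.1, because
$$(1+|x|^2)|h'(x)|\le\int\frac{(1+|z|^2)|g(z)|}{d(z,x)^2}\,d\rho(z).$$

Put $t=\delta/2$. The function $(t-u)_+|h|^2$ vanishes near $\operatorname{supp}g$ and belongs to $W^{1,2}(\widehat{\mathbb C})$. Pairing it with $\Delta u$, we find that the finite quantity $X=\int_{\{u<t\}}|h|^2|\nabla u|^2dA$ satisfies
$$X\le t\int|h|^2d\nu+2t\,X^{1/2}\Big(\int_{\{u<t\}}|h'|^2dA\Big)^{1/2}.$$
By (3.4), $X\lesssim M$.

Let $F$ be $0$ on $[0,\delta/4]$, $1$ on $[\delta/2,1]$, and linear in between. Put $\eta=F(u_1)F(u_2)$. We have just shown that $\int|h|^2|\nabla\eta|^2dA\lesssim M$.

The function $\eta$ equals $1$ near $\operatorname{supp}g$ and vanishes quasi-everywhere on $E$. A quasi-continuous $W^{1,2}$ function vanishing quasi-everywhere off $\Omega$ is a limit of functions in $C_c^\infty(\Omega)$ [1, Theorem 9.1.3]. We may take the approximants of $\eta$ equal to $1$ on a fixed neighborhood of $\operatorname{supp}g$. Each approximant $\eta_n$ satisfies $\int f\,\bar\partial\eta_n\,dA=0$. Applying the Cauchy-Pompeiu formula to $f\eta_n$ and passing to the limit, we obtain
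$$\int fg\,d\mu=\frac1\pi\int_\Omega f\,h\,\bar\partial\eta\,dA.$$
Since $\bar\partial\eta=0$ almost everywhere on $\Omega\setminus U_B$, the Cauchy-Schwarz inequality and duality give the result. $\square$

## 4. A covering lemma

We now choose weights for which the sets $G_B$ cover $\Omega$ and the sets $U_B$ have bounded overlap. Let $\mathcal B$ be the family of disks $B(a,r)$ with $r\in2^{\mathbb Z}$ and $a\in r\mathbb Z[i]$. Fix $\gamma=10^{-6}$.

A point $z\in\Omega$ is of the *first kind* if, for some $T>0$,
$$q(z,T)\ge\gamma\quad\text{and}\quad\omega_z(\widehat{\mathbb C}\setminus B(z,200T))\ge\gamma.\tag{4.1}$$
Otherwise it is of the *second kind*. For the first kind we use the weights
$$\kappa_B=\operatorname{Cap}(E\cap\overline B,\,E\setminus8B).$$

**Lemma 4.1.** *There is an absolute $\delta\in(0,\gamma]$ such that $\sum_{B\in\mathcal B}\kappa_B1_{G_B}\gtrsim1$ at all points of the first kind. Moreover, $\sum_{B\in\mathcal B}\kappa_B1_{U_B}\lesssim1$ on $\Omega$.*

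*Proof.* Let $z$ satisfy (4.1). By Lemma 2.2(c), $\sum_{t\le T}c(z,t)\ge2c_1$ for an absolute $c_1>0$. Let $\mathcal T$ be the set of those $t\le T$ in $2^{\mathbb Z}T$ for which $\sum_{t'\le t}c(z,t')\ge c_1$. Then $\sum_{t\in\mathcal T}c(z,t)\ge c_1$. By Lemma 2.2(a), there is an absolute $\delta\in(0,\gamma]$ such that $\omega_z(B(z,2t))\ge\delta$ for $t\in\mathcal T$.

For $t\in\mathcal T$ choose $B=B(a,r)\in\mathcal B$ with $8t\le r<16t$ and $|z-a|\le r/\sqrt2$. Different $t$ give different disks. We have $B(z,2t)\subset B$ and $8B\subset B(z,200T)$, so $z\in G_B$.

Let $v$ be the potential which is $0$ on $E\cap\overline B$ and $1$ on $E\setminus8B$. It is subharmonic in $8B$, so its mean $\bar v$ over $B(z,2t)$ is at least $v(z)\ge\gamma$. Test $c(z,t)$ with a standard cutoff times $1-v/\bar v$. Poincaré's inequality gives $c(z,t)\lesssim\kappa_B$. This proves the first assertion.

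For the second, let $y\in\Omega$. Then
$$\sum_B\kappa_B1_{U_B}(y)\le\frac4\delta\int\sum_{B:\ y\in U_B,\ \xi\in2B}\kappa_B\ d\omega_y(\xi).$$
Fix $\xi$. The inner sum contains boundedly many disks of each radius $r$. For each of them, monotonicity of capacity gives $\kappa_B\le\min\{c(\xi,3r),c^*(\xi,3r)\}$. Also, both $\omega_y(\widehat{\mathbb C}\setminus B(\xi,2r))$ and $\omega_y(B(\xi,4r))$ are at least $\delta/4$.

Take any finite set of these radii. Apply Lemma 2.2(a) with $T=3r/4$ for the largest, and Lemma 2.2(b) with $T=6r$ for the smallest. This bounds the total contribution of all but at most four radii, and each remaining radius contributes $O(1)$. $\square$

We fix this $\delta$ from now on.

**Lemma 4.2.** *There is a family $\mathcal F\subset\mathcal B$ such that the sets $G_B$, $B\in\mathcal F$, cover all points of the second kind, and $\sum_{B\in\mathcal F}1_{U_B}\lesssim1$.*

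*Proof.* For $z\in\Omega$, choose $B_z\in\mathcal B$ of least radius with $\omega_z(B_z)\ge4\gamma$. This is possible because $\omega_z$ has no atoms. Fewer than $10^5$ disks in $\mathcal B$ of half that radius cover $70B_z$. Hence
$$\omega_z(B_z)\ge4\gamma,\qquad\omega_z(\widehat{\mathbb C}\setminus70B_z)\ge1/2.\tag{4.2}$$
For $B\in\mathcal B$ of radius $r$, let $\hat B\in\mathcal B$ have radius $8r$ and center nearest to that of $B$. Then $2B\subset\hat B$ and $8\hat B\subset70B$. In particular $z\in G_{\hat B_z}$.

Go through $\mathcal B$ in any enumeration. Select $B$ if some point $z$ of the second kind has $B_z=B$ and lies in no $G_{\hat B'}$ with $B'$ selected earlier. Call one such $z$ the *witness* of $B$. Let $\mathcal F$ consist of the disks $\hat B$ with $B$ selected. The covering property is clear.

Suppose that $y\in U_{\hat B}$ for $N$ selected disks. We show that large $N$ is impossible. Averaging against $\omega_y$, we find a point $\xi$ in at least $\delta N/4$ of the disks $2\hat B$. Only boundedly many of these have a given radius. So we obtain selected disks $B_1,\dots,B_n$ with radii $r_1<\dots<r_n$, where $n\gtrsim N$. Since $\xi\in2\hat B_i$,
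$$B_i\subset B(\xi,23r_i),\quad 2\hat B_i\subset B(\xi,32r_i),\quad B(\xi,16r_i)\subset4\hat B_i,\quad8\hat B_i\subset B(\xi,80r_i).\tag{4.3}$$

The annuli $\{2^{-11}r_i<|x-\xi|<2^{11}r_{i+1}\}$ have bounded overlap. So one of them, say $\mathcal A$, has $20<i<n-20$ and $\omega_y(\mathcal A)\lesssim1/n$. Because $y\in U_{\hat B_1}\cap U_{\hat B_n}$, each complementary component of $\mathcal A$ has $\omega_y$-measure at least $\delta/4$. Thus a path from $y$ reaches any given circle $|x-\xi|=t$ in $\mathcal A$ before $E$ with probability at least $\delta/4$.

It follows that $V(x)=\omega_x(\mathcal A)$ has infimum $\lesssim1/n$ on each such circle. Extended by $1$ on $E\cap\mathcal A$ and corrected on a polar set, $V$ is nonnegative and superharmonic in $\mathcal A$. The weak Harnack inequality therefore gives
$$\text{(mean of $V$ over $\partial B(x,s)$)}\lesssim1/n\quad\text{if }\ \frac{r_i}8\le|x-\xi|\le400r_{i+1},\ \ s=\frac{|x-\xi|}{1000}.\tag{4.4}$$

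Put $\mathcal A'=\{r_i/2\le|x-\xi|\le100r_{i+1}\}$, and let $z$ be the witness of $B_i$ or $B_{i+1}$. We claim that
$$\omega_z(\mathcal A')\le\gamma+C/n.\tag{4.5}$$

First suppose that $R=|z-\xi|$ lies in $[r_i/8,400r_{i+1}]$. If $\omega_z(B(z,R/5))>1-\gamma$, then by (4.2) this disk meets both $B_z$ and the complement of $70B_z$. The radius $r$ of $B_z$ would then satisfy $69r\le2R/5$ and $R\le R/5+23r$, which is impossible. So the second condition in (4.1) holds with $T=R/1000$. Since $z$ is of the second kind, $q(z,T)<\gamma$. Now (4.4) gives (4.5).

For other values of $R$, extend $\omega_x(\mathcal A')$ by zero on $E\setminus\mathcal A'$. After correction on a polar set, it is subharmonic off $\mathcal A'$. By (4.4) it is $\lesssim1/n$ on the circles of radii $r_i/8$ and $400r_{i+1}$ about $\xi$. The maximum principle gives (4.5).

For large $n$, (4.2), (4.3) and (4.5) show that both witnesses satisfy
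$$\omega_z\big(B_z\cap B(\xi,r_i/2)\big)\ge2\gamma,\qquad\omega_z\big(\widehat{\mathbb C}\setminus B(\xi,100r_{i+1})\big)\ge\tfrac12-2\gamma.$$
In particular $B(\xi,r_i/2)$ meets $B_i$ and $B_{i+1}$, so it lies in $\hat B_i\cap\hat B_{i+1}$. By (4.3), both witnesses then belong to $G_{\hat B_i}\cap G_{\hat B_{i+1}}$. This contradicts the selection rule. $\square$

## 5. Testing conditions for the Cauchy transform

In this section $\sigma$ and $\mu$ are finite nonzero measures on $B(0,4)$ with $\mu(\operatorname{supp}\sigma)=0$. Put
$$T(\varphi,\psi)=\int\mathcal C(\varphi\sigma)\,\psi\,d\mu.$$
Norms of first arguments are taken in $L^2(\sigma)$, and those of second arguments in $L^2(\mu)$. We assume that, for all squares $Q$ and all $\varphi\in\mathcal S$,
$$\sigma(Q)\mu(Q)\le|Q|,\qquad\int|\mathcal C(1_Q\sigma)|^2d\mu\le\sigma(Q),\qquad|T(\varphi,1_Q)|\le\mu(Q)^{1/2}\|\varphi\|.\tag{5.1}$$
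For Lipschitz $p$ we have
$$|\mathcal C(p\varphi\sigma)-p\,\mathcal C(\varphi\sigma)|\le\operatorname{Lip}(p)\,\|\varphi\|_{L^1(\sigma)}.\tag{5.2}$$
So $T$ is defined on $\mathcal S\times\mathcal S$. The next two lemmas and their proofs remain valid with the two measures interchanged.

Fix a dyadic grid $\mathcal D$ in which the ancestors of each square exhaust the plane. Write $\ell_Q$ for side length and $Q^{(n)}$ for the $n$-th ancestor. Let $\mathcal S(\mathcal D)$ be defined like $\mathcal S$, using only squares in $\mathcal D$. Let $\mathcal P$ be the span of $1$ and $\bar z$.

**Lemma 5.1.** *For $Q\in\mathcal D$, $p\in\mathcal P$ and $\psi\in\mathcal S(\mathcal D)$, we have $|T(p1_Q,\psi)|\lesssim\|p1_Q\|\,\|\psi\|$.*

*Proof.* Applying (5.1) to squares centered at a point $b$, we get
$$\sigma(\overline B(b,t))\int_{|z-b|\ge t}\frac{d\mu(z)}{|z-b|^2}\lesssim1,\qquad t>0,$$
and the same with the measures interchanged. These are Muckenhoupt's conditions [12] for the two weighted Hardy inequalities. Hence
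$$\iint\frac{|\varphi(\zeta)\psi(z)|}{|\zeta-b|+|z-b|}\,d\sigma(\zeta)\,d\mu(z)\lesssim\|\varphi\|\,\|\psi\|.\tag{5.3}$$

We may assume $p=\bar z-\bar b$. For $I\in\mathcal D$, (5.1) and (5.2) give
$$|T(p1_I,\psi1_{3I})|\lesssim\sup_{3I}|p|\;\sigma(I)^{1/2}\,\|\psi1_{3I}\|.\tag{5.4}$$
By (5.3) at the center of $I$, the same holds with $\psi$ in place of $\psi1_{3I}$. This settles the case $b\notin5Q$. It also shows that squares shrinking to $b$ contribute an amount tending to zero.

If $b\in5Q$, partition $Q\setminus\{b\}$ into the maximal dyadic squares $I$ with $b\notin5I$. The squares $3I$ have bounded overlap, and $|p|\approx\ell_I$ on $3I$. So the terms (5.4) sum to the required bound. For $\zeta\in I$ and $z\notin3I$ we have $|z-\zeta|\gtrsim|z-b|+|\zeta-b|$, and (5.3) handles the rest. $\square$

We use weighted Alpert projections, as in [16]. For either measure, let $\Pi_Q$ be the orthogonal projection onto $1_Q\mathcal P$. Put
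$$\Pi_j=\sum_{\ell_Q=2^{-j}}\Pi_Q,\qquad D_Q=\sum_{Q'\text{ child of }Q}\Pi_{Q'}-\Pi_Q.$$
The $D_Q$ are mutually orthogonal projections, and functions in their ranges annihilate $1$ and $z$. Let $\Lambda_J(\varphi)$ be the norm of $T(\varphi,\cdot)$ on the range of $D_J$ in $L^2(\mu)$. By Lemma 5.1,
$$\sum_J\Lambda_J(p1_Q)^2\lesssim\|p1_Q\|^2,\qquad p\in\mathcal P.\tag{5.5}$$

We need the matrix Carleson embedding theorem of Culiuc and Treil [5, Theorem 1.1]. For the matrix measure $vv^*\sigma$, with $v=(1,z)^{\mathsf T}$, it reads as follows.

**(CT)** *Let $A_Q$ be nonnegative quadratic forms on $1_Q\mathcal P\subset L^2(\sigma)$. If $\sum_{Q\subset Q_0}A_Q(p1_Q)\le\|p1_{Q_0}\|^2$ for all $Q_0\in\mathcal D$ and $p\in\mathcal P$, then $\sum_QA_Q(\Pi_Q\varphi)\lesssim\|\varphi\|^2$.*

Following Nazarov, Treil and Volberg [13], fix a large absolute integer $n_0$. Call $J$ *good* if $\operatorname{dist}(J,\partial L)\ge\ell_J^{1/16}\ell_L^{15/16}$ for all dyadic $L\supset\hat J:=J^{(n_0)}$.

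**Lemma 5.2.** *Let $\varphi\in L^2(\sigma)$ and $e\in\{0,1\}$. For $\ell_J=2^{-j}$ put $\varphi^J=\Pi_{j+e}\varphi$. Then*
$$\sum_{J\ \mathrm{good}}\Lambda_J(\varphi^J)^2\lesssim\|\varphi\|^2.$$

*Proof.* All squares $J$ below are good. For $Q\in\mathcal D$, let $K(Q)$ be the largest dyadic $L\supset Q$ that maximizes $\sigma(L)\ell_L^{-5/2}$. If $K=K(Q)$ and $Q\subset L\subset K$, then $K(L)=K$. By maximality and (5.1),
$$\sigma(K^{(n)})\le2^{5n/2}\sigma(K),\qquad\frac{\sigma(L)\mu(L)}{\ell_L^2}\le\Big(\frac{\ell_L}{\ell_K}\Big)^{1/2}.\tag{5.6}$$
Write $\varphi_L$ for the $\sigma$-average over $L$, and put
$$\alpha(J,L)=\mu(J)^{1/2}\,\ell_L^{-1}(\ell_J/\ell_L)^{7/4}.$$
For any numbers $x_L\ge0$, the Cauchy-Schwarz inequality gives
$$\sum_J\Big(\sum_{L\supset J}\alpha(J,L)x_L\Big)^2\lesssim\sum_L\frac{\mu(L)}{\ell_L^2}\,x_L^2.\tag{5.7}$$

With $K=K(\hat J)$, we split $\varphi^J$ into four terms:
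$$(\varphi^J-\varphi_K)1_{\mathbb C\setminus\hat J}+(\varphi^J-\Pi_{\hat J}\varphi)1_{\hat J}+\big[\varphi_K+(\Pi_K\varphi-\varphi_K)1_{\hat J}\big]+(\Pi_{\hat J}\varphi-\Pi_K\varphi)1_{\hat J}.$$

*First term.* Let $\psi$ be a unit vector in the range of $D_J$, and put $k(\zeta)=\int\psi(z)(z-\zeta)^{-1}d\mu(z)$. Let $L\supsetneq\hat J$, and let $I$ be a child of $L$ not containing $J$. The two vanishing moments and the goodness of $J$ give
$$|k|+\ell_L|k'|\lesssim\alpha(J,L)\quad\text{on }I.\tag{5.8}$$

Let $\Delta_R$ denote the ordinary martingale differences for $\sigma$. On $I$,
$$\varphi^J-\varphi_I=\sum_{R\subset I,\ \ell_R>2^{-j-e}}\Delta_R\varphi+\sum_{R\subset I,\ \ell_R=2^{-j-e}}\Pi_R(\varphi-\varphi_R).$$
Integrate this against $k\,d\sigma$. In the second sum, move $\Pi_R$ onto $\bar k$ and expand $\varphi-\varphi_R$ in martingale differences. The slope of $\Pi_R\bar k$ is a covariance divided by a variance, so it is at most the Lipschitz constant of $k$ on $R$. Since each $\Delta_R\varphi$ has mean zero, we obtain
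$$\Big|\int_Ik\,(\varphi^J-\varphi_K)\,d\sigma\Big|\lesssim\alpha(J,L)\big[\sigma(L)^{1/2}\beta_L+\sigma(L)|\varphi_L-\varphi_K|\big],$$
where $\beta_L^2=\sum_{R\subset L}(\ell_R/\ell_L)\|\Delta_R\varphi\|^2$. We have $\sum\beta_L^2\lesssim\|\varphi\|^2$, so (5.7) and (5.1) handle the terms with $\beta_L$.

Put $y_{L,n}=\sigma(L)^{1/2}|\varphi_L-\varphi_{L^{(n)}}|$. Orthogonality gives $\sum_Ly_{L,n}^2\le n\|\varphi\|^2$. By (5.6) and (5.7), the remaining terms with $L\subset K$ contribute
$$\lesssim\sum_n2^{-n/2}\sum_Ly_{L,n}^2\lesssim\|\varphi\|^2.$$
For $L=K^{(n)}$ we have $\alpha(J,L)=2^{-11n/4}\alpha(J,K)$. So the terms with $L\supsetneq K$ add up to at most
$$\alpha(J,K)\,\sigma(K)^{1/2}\sum_n2^{-n/4}y_{K,n},$$
and (5.7) applies again. Thus
$$\sum_J\Lambda_J\big((\varphi^J-\varphi_K)1_{\mathbb C\setminus\hat J}\big)^2\lesssim\|\varphi\|^2.\tag{5.9}$$

*Second term.* It is a sum of boundedly many disjointly supported functions $p1_Q$, so Lemma 5.1 bounds its $\Lambda_J$ by its norm. It is also the sum of the $D_R\varphi$ over at most $n_0+1$ generations of $R\subset\hat J$. So the squared norms sum to $\lesssim\|\varphi\|^2$.

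*Third term.* Its contribution is $\sum_KA_K(\Pi_K\varphi)$, where
$$A_K(p1_K)=\sum_{J:\ K(\hat J)=K}\Lambda_J\big(p_K+(p-p_K)1_{\hat J}\big)^2.$$
For $K\subset Q_0$, the argument of $\Lambda_J$ equals $p1_{Q_0}-(p1_{Q_0}-p_K)1_{\mathbb C\setminus\hat J}$. So (5.5), together with (5.9) for $\varphi=p1_{Q_0}$, verifies the hypothesis of (CT).

*Fourth term.* Fix $K$ and put $\Phi_K=\sum_{K(R)=K}D_R\varphi$. The fourth term is $\Pi_{\hat J}\Phi_K$, and $\sum_K\|\Phi_K\|^2\le\|\varphi\|^2$. We apply (CT) to $\Phi_K$, with
$$A_Q(p1_Q)=\sum_{J:\ \hat J=Q}\Lambda_J(p1_Q)^2\quad\text{if }K(Q)=K,$$
and $A_Q=0$ otherwise. It suffices to check the hypothesis when $K(Q_0)=K$. By (5.8),
$$\Lambda_J(p1_{\hat J})\lesssim\Lambda_J(p1_{Q_0})+\sum_{\hat J\subsetneq L\subset Q_0}\alpha(J,L)\,\sigma(L)^{1/2}\|p1_L\|.$$
By (5.5)–(5.7), the sum of the squares is
$$\lesssim\|p1_{Q_0}\|^2+\sum_{L\subset Q_0}(\ell_L/\ell_K)^{1/2}\|p1_L\|^2\lesssim\|p1_{Q_0}\|^2.\qquad\square$$

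**Proposition 5.3.** *Under (5.1), $\|\mathcal C(\varphi\sigma)\|_{L^2(\mu)}\lesssim\|\varphi\|$ for all $\varphi\in L^2(\sigma)$.*

*Proof.* Let $\psi\in L^2(\mu)$ have compact support disjoint from $\operatorname{supp}\sigma$. Such functions are dense. We have $T(\Pi_n\varphi,\Pi_n\psi)\to T(\varphi,\psi)$, with a bound for large $n$ that does not depend on the grid. Also
$$T(\Pi_n\varphi,\Pi_n\psi)=T(\Pi_0\varphi,\Pi_0\psi)+\sum_{j=0}^{n-1}\sum_{\ell_J=2^{-j}}\big[T(\Pi_{j+1}\varphi,D_J\psi)+T(D_J\varphi,\Pi_j\psi)\big].$$
The first term is $\lesssim\|\varphi\|\|\psi\|$ by Lemma 5.1.

We average over the standard random dyadic grids, using Hytönen's independence argument [8]. The bracket depends only on the position of $J$. Goodness depends only on how the ancestors of $J$ are placed relative to $J$, which is independent of that position. Its probability is the same for all $J$, and is at least $1/2$ if $n_0$ is large. So the expected sum is at most twice the expected sum over good squares, in absolute value. By Lemma 5.2 and its symmetric version, this is $\lesssim\|\varphi\|\|\psi\|$. $\square$

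## 6. Carleson measures

**Theorem 6.1.** *Let $\Omega\subset\mathbb C$ be any open set, and let $\mu$ be a positive Borel measure on $\Omega$, finite on compact sets. The following are equivalent:*

(a) *$\mu$ is a Carleson measure for $A^2(\Omega)$;*

(b) *for some $M$, (1.1) holds for all disks $B$;*

(c) *for some $M$, (1.2) and (1.3) hold for all disks $B$ and squares $Q$.*

*The least constants in (b) and (c) are comparable to $\|\mu\|_\Omega$, with absolute constants.*

*Proof.* Proposition 2.3 gives (a)$\Rightarrow$(b)$\Rightarrow$(c), since (2.3) implies (1.3).

Assume (c). Proposition 5.3, applied to $\tilde\nu_B$ and $\tilde\mu_B/M$, gives (2.3) for every $B$. Put $\theta_B=C\kappa_B+1_{\mathcal F}(B)$ with a large absolute $C$. By Lemmas 4.1 and 4.2,
$$\sum_{B\in\mathcal B}\theta_B1_{G_B}\ge1\quad\text{and}\quad\sum_{B\in\mathcal B}\theta_B1_{U_B}\lesssim1\qquad\text{on }\Omega.$$
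Proposition 3.2 now yields
$$\int|f|^2d\mu\le\sum_B\theta_B\int_{G_B}|f|^2d\mu\lesssim M\sum_B\theta_B\int_{U_B}|f|^2dA\lesssim M\int_\Omega|f|^2dA.\qquad\square$$

*Remark.* The equivalence of (a) and (b) does not use Section 5, because (b) gives (1.2) and (2.3) directly.

## 7. Applications

**7.1. Weighted Fock spaces.** For real $\alpha$, let $F^2_\alpha(\Omega)$ be the space of holomorphic functions on $\Omega$ with
$$\|f\|^2=\int_\Omega|f|^2e^{-|z|^2}(1+|z|)^{-\alpha}dA<\infty.$$
For $\Omega=\mathbb C$ these are the Hilbert Fock-Sobolev spaces of all real orders [3, Theorem 4.2]. As in [3], $\mu$ is a Carleson measure for this space if $\int|f|^2e^{-|z|^2}d\mu\le C\|f\|^2$.

**Theorem 7.1.** *A measure $\mu$ is a Carleson measure for $F^2_\alpha(\Omega)$ if and only if the measures $(1+|b|)^\alpha\mu|_{B(b,1)}$ satisfy (1.2) and (1.3) for the open sets $\Omega\cap B(b,3)$, uniformly in $b\in\mathbb C$.*

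*Proof.* By Theorem 6.1, the condition says that
$$(1+|b|)^\alpha\int_{B(b,1)}|F|^2d\mu\lesssim\int_{\Omega\cap B(b,3)}|F|^2dA,\qquad F\in A^2(\Omega\cap B(b,3)).\tag{7.1}$$
If $f=Fe^{z\bar b-|b|^2/2}$, then $|f|^2e^{-|z|^2}=|F|^2e^{-|z-b|^2}$. So summing (7.1) over $b\in\mathbb Z[i]$ proves sufficiency.

Conversely, for a Carleson measure the same substitution bounds the left side of (7.1) by $C\int_\Omega|F|^2e^{-|z-b|^2/2}dA$, for all $F$ holomorphic on $\Omega$. In particular $(1+|b|)^\alpha\mu(B(b,1))\lesssim1$.

Let $F$ be a unit vector in $A^2(\Omega\cap B(b,3))$, extended by zero. Let $\chi$ be a standard cutoff, equal to $1$ on $B(b,2)$ and supported in $B(b,3)$. Put $R=\pi^{-1}\mathcal C(F\,\bar\partial\chi\,dA)$. Then $\chi F-R$ is holomorphic on $\Omega$, and
$$\int|R|^2e^{-|z-b|^2/2}dA\lesssim1,\qquad\sup_{B(b,1)}|R|\lesssim1.$$
Writing $F=(\chi F-R)+R$ on $\Omega\cap B(b,1)$ gives (7.1). $\square$

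For $\Omega=\mathbb C$, (7.1) reduces to $\mu(B(b,1))\lesssim(1+|b|)^{-\alpha}$. This is the case $n=1$, $p=2$ of [3, Theorem 5.13(1)].

**7.2. Compact embeddings.**

**Corollary 7.2.** *The embedding $A^2(\Omega)\to L^2(\mu)$ is compact if and only if the least constant in (1.2) and (1.3) for $\mu|_{\Omega\setminus K}$ tends to zero as the compact set $K$ exhausts $\Omega$.*

*Proof.* The embedding into $L^2(\mu|_K)$ is compact by Montel's theorem, and multiplication by $1_{\Omega\setminus K}$ tends strongly to zero on $L^2(\mu)$. So compactness is equivalent to $\|\mu|_{\Omega\setminus K}\|_\Omega\to0$. Apply Theorem 6.1. $\square$

**7.3. Reproducing kernels.** Let $k_z$ be the normalized Bergman kernel of $\Omega$, and put $[\mu]_\Omega=\sup_z\int|k_z|^2d\mu$. The next result shows that the Carleson problem for plane domains contains the discrete two weight problem for the Cauchy transform. The choice of radii is familiar from homogenization in perforated domains [4].

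**Proposition 7.3.** *Let $\sigma=\sum\sigma_j\delta_{a_j}$ be a finite sum of positive point masses, and let $\mu$ be a finite measure whose compact support misses the points $a_j$. Put*
$$\Omega_t=B(0,t)\setminus\bigcup_j\overline B(a_j,e^{-t/\sigma_j}),\qquad\varphi_z(\zeta)=(\bar z-\bar\zeta)^{-1}.$$
*Then*
$$\lim_{t\to\infty}2\pi t\,\|\mu\|_{\Omega_t}=\|\mathcal C\|^2_{L^2(\sigma)\to L^2(\mu)},\qquad\limsup_{t\to\infty}2\pi t\,[\mu]_{\Omega_t}\le\sup_z\frac{\|\mathcal C(\varphi_z\sigma)\|^2_{L^2(\mu)}}{\|\varphi_z\|^2_{L^2(\sigma)}}.$$

*Proof.* Let $V$ be the span of the functions $(z-a_j)^{-1}$. Direct integration gives
$$\|\mathcal C(\varphi\sigma)\|^2_{A^2(\Omega_t)}=(2\pi t+O(\log t))\,\|\varphi\|^2_{L^2(\sigma)}.\tag{7.2}$$
Let $Rf\in V$ have the same periods as $f$. Use the orthogonality of Laurent monomials on disjoint annuli around the holes, and on an annulus $R_0<|z|<t$. This gives $\|Rf\|\le(1+o(1))\|f\|$, and $|f-Rf|=O(\|f\|/t)$ on $\operatorname{supp}\mu$.

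A projection of norm $1+o(1)$ differs by $o(1)$ from the orthogonal projection $P_V$ onto its range. So the embedding $J$ into $L^2(\mu)$ satisfies $\|J-JP_V\|=o(t^{-1/2})$. Together with (7.2), this proves the first assertion.

The vector $P_Vk_z$ has norm at most $1$ and is a multiple of the reproducing kernel of $V$. By (7.2), the direction of that kernel differs from that of $\mathcal C(\varphi_z\sigma)$ by $o(1)$, uniformly in $z$. This proves the second assertion. $\square$

**Corollary 7.4.** *The ratio $\|\mu\|_\Omega/[\mu]_\Omega$ is unbounded over finitely connected circle domains.*

*Proof.* Fix a small $\varepsilon$ and a large $N$. Let $\sigma$ give mass $N^{-2}$ to each point of $N^{-1}\mathbb Z[i]\cap B(0,1)$. Let $\mu$ be $\varepsilon^{-2}dA$ on the points of $B(0,\varepsilon)$ at distance at least $1/(4N)$ from this lattice. Testing on $\varphi(\zeta)=\bar\zeta^{-1}1_{\{|\zeta|>2\varepsilon\}}$ gives $\|\mathcal C\|^2\gtrsim\log(1/\varepsilon)$.

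If $|z|\ge1/2$, then $|\mathcal C(\varphi_z\sigma)|\lesssim\|\varphi_z\|_{L^2(\sigma)}$ on $\operatorname{supp}\mu$. For $|z|<1/2$, split the Cauchy kernel at distance $\varepsilon$ and use Schur's test on the near part. This gives
$$\|\mathcal C(\varphi_z\sigma)\|_{L^2(\mu)}\lesssim\varepsilon^{-1}\|\varphi_z\|_{L^1(\sigma)}+\|\varphi_z\|_{L^2(\sigma)}.$$
With $s=\operatorname{dist}(z,\operatorname{supp}\sigma)$, we have
$$\|\varphi_z\|_{L^1(\sigma)}\lesssim1+\frac1{N^2s},\qquad\|\varphi_z\|_{L^2(\sigma)}\gtrsim\sqrt{\log N}+\frac1{Ns}.$$
So for large $N$ the supremum in Proposition 7.3 is bounded independently of $\varepsilon$. $\square$

A disjoint union of rescaled copies of these examples is a bounded open set carrying a measure with $[\mu]_\Omega<\infty=\|\mu\|_\Omega$.

## References

1. D. R. Adams and L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.
2. T. Bagby, *The modulus of a plane condenser*, J. Math. Mech. 17 (1967).
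3. H. R. Cho, B. R. Choe and H. Koo, *Fock-Sobolev spaces of fractional order*, arXiv preprint, 2013.
4. D. Cioranescu and F. Murat, *A strange term coming from nowhere*, in Topics in the Mathematical Modelling of Composite Materials, Birkhäuser, 1997.
5. A. Culiuc and S. Treil, *The Carleson embedding theorem with matrix weights*, arXiv:1508.01716.
6. M. J. González, *Carleson measures on simply connected domains*, arXiv:1902.04253.
7. W. W. Hastings, *A Carleson measure theorem for Bergman spaces*, Proc. Amer. Math. Soc. 52 (1975).
8. T. Hytönen, *The sharp weighted bound for general Calderón-Zygmund operators*, Ann. of Math. 175 (2012).
9. M. Lacey, E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero and B. Wick, *Two weight inequalities for the Cauchy transform from $\mathbb R$ to $\mathbb C_+$*, arXiv:1310.4820.
10. J. Li, C.-Y. Shen, E. Sawyer and B. Wick, *Two-weight T1 theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve*, arXiv:2610.16123.
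11. D. Luecking, *A technique for characterizing Carleson measures on Bergman spaces*, Proc. Amer. Math. Soc. 87 (1983).
12. B. Muckenhoupt, *Hardy's inequality with weights*, Studia Math. 44 (1972).
13. F. Nazarov, S. Treil and A. Volberg, *The $Tb$-theorem on non-homogeneous spaces*, Acta Math. 190 (2003).
14. V. L. Oleinik and B. S. Pavlov, *Embedding theorems for weighted classes of harmonic and analytic functions*, J. Soviet Math. 2 (1974).
15. S. Port and C. Stone, *Brownian Motion and Classical Potential Theory*, Academic Press, 1978.
16. R. Rahm, E. Sawyer and B. Wick, *Weighted Alpert wavelets*, J. Fourier Anal. Appl. 27 (2021).
17. *Two-weight T1 theorem for the Riesz transform*, arXiv:2612.32079.
18. *The two-weight inequality for the Bergman projection*, arXiv:2612.29007.
19. *Toeplitz operators on Bergman spaces of bounded domains with bounded intrinsic geometry*, arXiv:2612.14332.
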